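\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\begin{document}
\title[Characters, word maps, and eigenvalue statistics]{Character theory of unitary
groups, equidistribution of word maps, and eigenvalue statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper has two aims. The first is to determine the distribution of a fixed word
in large independent random unitary matrices. Let $F$ be the free group on
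$x_1,\ldots,x_d$, let $X_1,\ldots,X_d$ be independent and distributed according to
Haar measure $m$ on $\SU(n)$, and, for $w\in F$, let $\mu_w$ be the law of
\[
W=w(X_1,\ldots,X_d).
\]
For an irreducible character $\chi$ of $\SU(n)$ put $b_\chi=\E\,\chi(W)$. The
\emph{size} $|\chi|$ is the least value of $\sum_i|\lambda_i|$ over the highest
weights $\lambda\in\Z^n$ which represent $\chi$. Call $w$ a \emph{non-power} if
$w\neq1$ and $w$ is not a proper power in $F$.

\medskip\noindent
{\bf Theorem A.} {\em Let $w$ be a non-power. Then, in the total variation norm,
\[
\|\mu_w-m\|=\mathcal O(1/n),\qquad(n\to\infty).
\]
More precisely, for every integer $A\geq0$,
\begin{equation}\label{Eq:Main}
\Big\|\mu_w-\sum_{|\chi|\leq A}b_\chi\,\overline\chi\cdot m\Big\|
=\mathcal O(n^{-A-1}).
\end{equation}}

The sum in (\ref{Eq:Main}) has a bounded number of terms. The rate $1/n$ is attained
by the commutator, and for proper powers $\|\mu_w-m\|$ does not tend to zero. The
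proof rests on two estimates. In the second, $P_t$ denotes the heat semigroup of
$\SU(n)$, normalized as at the end of this introduction.

\medskip\noindent
{\bf Theorem B.} {\em Let $w$ be a cyclically reduced non-power of length $\ell$.
\begin{enumerate}
\item If $1\leq s=|\chi|\leq n/2$, then $|b_\chi|\leq(\ell s)^{\ell s}/\chi(1)$.
\item Given integers $k\geq1$ and $A\geq0$, there is a constant $C$ such that, for
all $t>0$ and all smooth $f$ with $|f|\leq1$,
\[
\big|\E\,\big((1-P_t)^kf\big)(W)\big|\ll(nt)^k(\log n)^C+n^{-A-1}.
\]
\end{enumerate}}

Our second aim is to settle the problem of local universality for words: do the
eigenvalues of $W$, on the scale of their mean spacing, behave like those of a single
Haar unitary matrix? Convergence in total variation answers this for all spectral
statistics at once.

\medskip\noindent
{\bf Theorem C.} {\em Let $w$ be a non-power, let $W$ be its value at independent
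Haar elements of $\U(n)$, and let $\omega$ be an independent uniform point of the unit
circle. Then the law of $\omega W$ is within $\mathcal O(n^{-2})$ of Haar measure on
$\U(n)$ in total variation. In particular:
\begin{enumerate}
\item the eigenangles of $\omega W$, multiplied by $n/(2\pi)$, converge in law to the
sine process;
\item the smallest gap between eigenangles of $W$ exceeds $xn^{-4/3}$ with probability
tending to $\exp(-x^3/(72\pi))$;
\item the variables $\max_{|z|=1}\log|\det(1-zW)|-\log n+\frac34\log\log n$ are tight.
\end{enumerate}
If $w\notin[F,F]$, the factor $\omega$ may be omitted throughout.}

\medskip
The earlier results on a general word are of a coarser kind. By Voiculescu's theorem
\cite{Voi}, the empirical spectral measure of $W$ becomes uniform. R\u adulescu
\cite{Rad} and Mingo, \'Sniady and Speicher \cite{MSS} found the Gaussian limit of
$\tr W^j$ for fixed $j$, and Magee and Puder \cite{MP} expanded the moments of such
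traces in powers of $1/n$. For $\chi$ in a stable family, Magee and de la Salle
\cite{MdS} proved $b_\chi\ll\chi(1)^{-1/6}$; this was sharpened by Ta Shma \cite{Ta}.
Avni and Glazer \cite{AG} estimated the coefficients of the characteristic polynomial
of $W$. With Larsen \cite{AGL} they obtained small ball estimates and bounds for
general $b_\chi$, which apply to convolution powers of $\mu_w$; see also \cite{Lq}.
For finite simple groups, almost uniformity of a product of two disjoint words is a
theorem of Larsen, Shalev and Tiep \cite{LST}. As far as we know, neither the
convergence in Theorem~A nor the sine process limit was known beyond words of special
form, such as commutators, for which $b_\chi$ is given by a product formula. We do not
treat orthogonal or symplectic groups.

Our use of character expansions follows the work of M\"uller and Schlage-Puchta \cite{MSP} on Fuchsian
groups. They expand the number of solutions of a relation in $S_n$ into characters,
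and bound the Fourier coefficients of power words in terms of the degree. They also
control characters pointwise on permutations with few cycles, which a
conjugation-invariant random walk reaches with high probability. The characters of
small degree then supply an asymptotic expansion, and the others an error term. Here
the traces $\tr W^j$ play a role similar to that of cycle counts, and we use a walk, Brownian motion, for smoothing.
A compact group, however, has infinitely many characters, and those of large size are
beyond the reach of Theorem~B~(i). The role of Theorem~B~(ii) is to show that they can
be damped by the walk at negligible cost.

Section~\ref{Sec:Char} contains the character estimates and proves Theorem~B~(i). The
main tool is the stacking of a non-power, due to Louder and Wilton \cite{LW}. Stackings
and related structures have been applied to word measures by Shomroni and Ta Shma
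\cite{ST,Ta}, and our argument may be viewed as an operator analogue of the
polymatroid inequality of \cite{ST}. Section~\ref{Sec:Walk} proves Theorem~B~(ii) by
integrating by parts along the word map. This way of upgrading weak convergence is
familiar from Malliavin calculus; cf.\ \cite{NP}. To make it uniform in $n$ we use the
strong convergence theorem of Bordenave and Collins \cite{BC}, and the interpolation
method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTH}. Theorems~A and~C are
deduced in Section~\ref{Sec:Equi}.

\medskip\noindent
{\bf Some notation.} We write $G=\SU(n)$ and $X=(X_1,\ldots,X_d)$, and use the same
letter for $u\in F$ and for the matrix $u(X)$. The measure $\mu_w$ is invariant under
conjugation and depends only on the conjugacy class of $w$. We may therefore assume
throughout that
\[
w=y_1\cdots y_\ell,\qquad y_p=x_{i_p}^{\varepsilon_p},\quad\varepsilon_p=\pm1,
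\]
is a cyclically reduced non-power, and we put $\kappa=1/(4\ell+4)$. Constants,
including $c>0$, may depend on $w$, $k$ and $A$, but not on $n$, which is taken
sufficiently large.

The Lie algebra $\mathfrak g$ of $G$ carries the scalar product
$\langle H,H'\rangle=-\tr HH'$, with orthonormal basis $(e_a)$. Let $\partial_a$ be the
derivative along $g\mapsto\exp(te_a)g$, and put $\Delta=\sum_a\partial_a^2$ and
$P_t=e^{t\Delta}$. We need two standard consequences of the fact that $G$ has Ricci
curvature $n/2$. First, a real $L$-Lipschitz function $\varphi$ on $G^d$ satisfies
\begin{equation}\label{Eq:Conc}
\Pb(|\varphi-\E\varphi|>r)\leq2\exp(-cnr^2/L^2);
\end{equation}
cf.\ \cite[Sec.~4.4]{AGZ}. Second,
$\|\partial_aP_tf\|_\infty\leq t^{-1/2}\|f\|_\infty$; cf.\ \cite[Sec.~4.7]{BGL}. Since
$\partial_a$ commutes with $P_t$, this gives
\begin{equation}\label{Eq:Grad}
\|\partial_{a_1}\cdots\partial_{a_r}P_tf\|_\infty\leq(r/t)^{r/2}\|f\|_\infty.
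\end{equation}

\section{Character estimates for word measures}\label{Sec:Char}

We derive Theorem~B~(i) from an inequality which holds in every compact group.

\begin{theorem}\label{Thm:Stack}
Let $\chi$ be an irreducible character of a compact group $\Gamma$. Suppose that $x_i$
occurs in $w$ exactly $m_i^+$ times with exponent $1$ and $m_i^-$ times with exponent
$-1$. Then
\[
\Big|\int_{\Gamma^d}\chi(w)\Big|\leq\frac1{\chi(1)}\prod_{i=1}^d
\big\langle\chi^{m_i^+}\,\overline\chi^{\,m_i^-},1\big\rangle.
\]
\end{theorem}

Equality holds for the commutator, by the formula of Frobenius.

\subsection{Estimates for degrees and character values}
The irreducible characters of $G$ correspond to weakly decreasing $\lambda\in\Z^n$,
taken modulo $(1,\ldots,1)$. We normalize by $\lambda_{\lceil n/2\rceil}=0$. Then $0$ is
a median of the entries, so that
\[
|\chi|=\sum_i|\lambda_i|=\min_{r\in\R}\sum_i|\lambda_i-r|.
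\]
The positive entries and the moduli of the negative entries form partitions $\alpha$
and $\beta$, and $\chi$ is a constituent of $\tr^{|\alpha|}\,\overline{\tr}^{\,|\beta|}$.
Define $c_\chi$ by $\Delta\chi=-c_\chi\chi$.

\begin{lemma}\label{Lem:Elem}
Let $\chi,\nu$ be irreducible characters of $G$, and let $s=|\chi|$.
\begin{enumerate}
\item There are at most $4^s$ irreducible characters of size $s$.
\item We have $ns/2\leq c_\chi\leq ns+s^2$.
\item If $1\leq s\leq n/2$, then $\chi(1)\geq(n/(4s))^s$.
\item Counted with multiplicity, $\chi\nu$ has at most $(s+|\nu|)^{|\nu|}$ irreducible
constituents, all of size at most $s+|\nu|$. A product of $r$ factors $\chi$ or
$\overline\chi$ has at most $(rs)!$ irreducible constituents.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There are at most $(s+1)2^s$ pairs $(\alpha,\beta)$ of total weight $s$.

(ii) The Casimir eigenvalue is
\[
c_\chi=\sum_i\lambda_i^2-\frac1n\Big(\sum_i\lambda_i\Big)^2
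+\frac12\sum_{i,j}|\lambda_i-\lambda_j|.
\]
The first two terms together lie in $[0,s^2]$. The last is at most $ns$, and it is at
least $ns/2$ because $\sum_i|\lambda_i-\lambda_j|\geq s$ for each $j$.

(iii) By Weyl's formula,
$\chi(1)=\prod_{i<j}\big(1+(\lambda_i-\lambda_j)/(j-i)\big)$, and each factor is at
least $1$. We have $\lambda_j=0$ for $s<j\leq n-s$. Pairing an entry $\lambda_i=r>0$
with these $j$ contributes at least
\[
\prod_{j=s+1}^{n-s}\frac{j+r}{j}=\prod_{j=1}^r\frac{n-s+j}{s+j}
\geq\Big(\frac n{4s}\Big)^r.
\]
Negative entries are treated symmetrically.

(iv) By Pieri's rule, the constituents of $\chi\cdot\tr$ arise by increasing one entry
of $\lambda$ by $1$, and each has multiplicity one. Their number is the number of
distinct entries of $\lambda$, which is at most $s+1$, and their size is at most $s+1$.
The same holds for $\chi\cdot\overline{\tr}$. Both claims follow by iteration.
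\end{proof}

The next lemma says that all characters are small at an element whose powers have small
traces. It replaces the bound in terms of the number of cycles in \cite[Lemma~5]{MSP}.

\begin{lemma}\label{Lem:Cauchy}
For $g\in G$ and $0<z<1$ we have
\[
\sum_\chi z^{|\chi|}|\chi(g)|^2\leq
\exp\bigg(\frac2{1-z}\sum_{j\geq1}\frac{z^j}{j}\big(1+|\tr g^j|^2\big)\bigg).
\]
\end{lemma}

\begin{proof}
Koike's formula \cite{Koike} expresses $\chi$ through skew Schur functions of the
eigenvalues:
$\chi(g)=\sum_\zeta(-1)^{|\zeta|}s_{\alpha/\zeta}(g)\,s_{\beta/\zeta'}(\overline g)$.
By the Cauchy--Schwarz inequality, the sum in question is at most the square of
$\sum_{\alpha,\zeta}z^{|\alpha|}|s_{\alpha/\zeta}(g)|^2$. By
\cite[Chap.~I, Sec.~5, Ex.~28]{Mac}, this last sum equals
\[
\prod_{i\geq1}\frac1{(1-z^i)\det(1-z^i\,g\otimes\overline g)}
=\exp\bigg(\sum_{j\geq1}\frac{z^j}{1-z^j}\cdot\frac{1+|\tr g^j|^2}{j}\bigg).
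\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Stack}}
Read $w$ cyclically, and let the \emph{junction} $p\in\Z/\ell\Z$ be the point between
$y_p$ and $y_{p+1}$. The letter $y_p$ has an initial junction $p^-$ and a terminal
junction $p^+$: we put $(p^-,p^+)=(p-1,p)$ if $\varepsilon_p=1$, and
$(p^-,p^+)=(p,p-1)$ otherwise. As $w$ is cyclically reduced, no junction is initial for
two occurrences of the same generator, or terminal for two of them.

Louder and Wilton \cite[Sec.~3]{LW} prove that the loop which $w$ traces in the rose
$\mathcal R$ with $d$ petals lifts to an embedded loop in $\mathcal R\times\R$. Ordering
the junctions by height, we obtain a total order $\prec$ such that
\begin{equation}\label{Eq:Stack}
p^-\prec q^-\iff p^+\prec q^+\qquad\text{whenever }i_p=i_q.
\end{equation}
This is the only place in the proof where we use that $w$ is not a proper power.

Let $\rho$ be a unitary matrix representation affording $\chi$, and let $N=\chi(1)$. Put
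$\rho_p=\rho$ if $\varepsilon_p=1$, and $\rho_p=\overline\rho$ otherwise. Then
\begin{equation}\label{Eq:Network}
\chi\big(w(g_1,\ldots,g_d)\big)=\sum_v\prod_{p}\rho_p(g_{i_p})_{v(p^-),\,v(p^+)},
\end{equation}
where $v$ runs over all maps from the junctions to $\{1,\ldots,N\}$. Fix a generator
$x_i$ which occurs in $w$, and list its occurrences $p_1,\ldots,p_r$ in the order given
by (\ref{Eq:Stack}). The integral of $\rho_{p_1}\otimes\cdots\otimes\rho_{p_r}$ is the
orthogonal projection onto the invariant tensors. Integration over $g_i$ therefore
replaces the corresponding factors in (\ref{Eq:Network}) by
\begin{equation}\label{Eq:Proj}
\sum_{T}T\big(v(p_1^-),\ldots,v(p_r^-)\big)\,
\overline{T\big(v(p_1^+),\ldots,v(p_r^+)\big)},
\end{equation}
where $T$ runs over an orthonormal basis of the invariants. This basis has
$\langle\chi^{m_i^+}\overline\chi^{\,m_i^-},1\rangle$ elements. It thus suffices to
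choose the bases in such a way that every selection of one $T$ for each generator
contributes at most $1/N$ in modulus.

Decompose the tensor product orthogonally into irreducibles, one factor at a time. The
resulting basis elements $T$ correspond to chains of irreducible representations
$U_0,\ldots,U_r$, with $U_0$ and $U_r$ trivial, together with isometric intertwiners
$U_j\to U_{j-1}\otimes\rho_{p_j}$. Write $S_j(v):U_j\to U_{j-1}$, $1\leq v\leq N$, for
the components of the $j$-th intertwiner, and put $N_j=\dim U_j$. Then
\[
T(v_1,\ldots,v_r)=S_1(v_1)\cdots S_r(v_r),
\]
and
\[
\sum_vS_j(v)^*S_j(v)=1,\qquad\sum_vS_j(v)S_j(v)^*=N_j/N_{j-1}.
\]
Indeed, the last sum is the partial trace of an invariant projection of rank $N_j$, and
so is a scalar by Schur's lemma. For $p=p_j$ put $h_p=\log(N_j/N_{j-1})$ and
$\tilde S_p=e^{-h_p/4}S_j$. Since $\sum_jh_{p_j}=0$, the tensor $T$ is also the product
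of the $\tilde S_{p_j}$, and
\begin{equation}\label{Eq:Norm}
\sum_v\tilde S_p(v)^*\tilde S_p(v)=e^{-h_p/2},\qquad
\sum_v\tilde S_p(v)\tilde S_p(v)^*=e^{h_p/2}.
\end{equation}
Moreover $N_1=N_{r-1}=N$, so that $h_{p_1}=\log N$ and $h_{p_r}=-\log N$.

Now fix a selection of tensors. By (\ref{Eq:Proj}), each generator gives rise to two
matrix products, one indexed by initial junctions and a conjugate one indexed by
terminal junctions. By (\ref{Eq:Stack}), the junctions appear in increasing order in
every one of these products. Each junction $p$ appears exactly twice, in two different
products, once for $y_p$ and once for $y_{p+1}$. Form the tensor product of all the
matrix products and sum over $v$. The result is the composition, in the order $\prec$,
of operators
\[
O_p=\sum_{v=1}^NS(v)\otimes S'(v)\otimes\mathrm{id},
\]
where $S$ is $\tilde S_p$ or its complex conjugate, and $S'$ is $\tilde S_{p+1}$ or its
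complex conjugate. The composition maps a one-dimensional space to a one-dimensional
space. Writing $O_p$ as a row of operators times a column, and using (\ref{Eq:Norm}), we
get
\[
\|O_p\|\leq\Big\|\sum_vS(v)S(v)^*\Big\|^{1/2}\Big\|\sum_vS'(v)^*S'(v)\Big\|^{1/2}
=e^{(h_p-h_{p+1})/4}.
\]
The roles of $S$ and $S'$ can be exchanged, whence $\|O_p\|\leq e^{-|h_p-h_{p+1}|/4}$.
The cyclic sequence $(h_p)$ takes both values $\pm\log N$. Therefore
$\sum_p|h_p-h_{p+1}|\geq4\log N$, and $\prod_p\|O_p\|\leq1/N$. \qed

\subsection{Statistics of word values}
Theorem~\ref{Thm:Stack} and Lemma~\ref{Lem:Elem}~(iv) give Theorem~B~(i), since
$\prod_i((m_i^++m_i^-)s)!\leq(\ell s)^{\ell s}$. Together with
Lemma~\ref{Lem:Elem}~(iii), this yields $|b_\chi|\leq(4\ell^\ell s^{\ell+1}/n)^s$, and
hence the following.

\begin{corollary}\label{Cor:Coeff}
For characters of fixed size $s$ we have $b_\chi\ll_s n^{-s}$. Uniformly for
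$|\chi|\leq n^\kappa$ we have $|b_\chi|\leq n^{-|\chi|/2}$.
\end{corollary}

\begin{lemma}\label{Lem:Stat}
\begin{enumerate}
\item For $1\leq j\leq n^\kappa$ and $r>0$ we have
$\Pb(|\tr W^j|>1+rj)\leq4e^{-cr^2}$.
\item For each $u\in F\setminus\{1\}$, every moment of $|\tr u|$ is bounded as
$n\to\infty$.
\item If $h$ is a linear combination of characters of size at most $K\leq n^\kappa/2$,
then $\E|h(W)|^2\leq2\int|h|^2\,dm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Murnaghan--Nakayama rule, $\tr g^j$ is an alternating sum of $j$ hook
characters of size $j$. Hence $|\E\tr W^j|\leq jn^{-j/2}\leq1$. The function $\tr W^j$
is Lipschitz on $G^d$ with constant $j\ell\sqrt n$. Apply (\ref{Eq:Conc}) to its real and
imaginary parts.

(ii) The word $u$ is conjugate to a power of a cyclically reduced non-power, to which
(i) applies.

(iii) We have $\E|h(W)|^2=\sum_\nu b_\nu\langle h,h\nu\rangle$, and only characters with
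$|\nu|\leq2K$ occur. The matrix $(\langle\chi\nu,\chi'\rangle)_{|\chi|,|\chi'|\leq K}$ has
non-negative entries. By Lemma~\ref{Lem:Elem}~(iv), its row and column sums, and hence
its norm, are at most $(3K)^{|\nu|}$. Thus
\[
\E|h(W)|^2\leq\Big(1+\sum_{s\geq1}\big(12Kn^{-1/2}\big)^s\Big)\int|h|^2\,dm,
\]
and $K\leq n^{1/8}$.
\end{proof}

\section{Word measures and Brownian motion}\label{Sec:Walk}

Theorem~B~(ii) will follow from two estimates. The first is crude, but needs no
smoothing of the test function.

\begin{proposition}\label{Prop:Crude}
For smooth $f$ with $|f|\leq1$ and $\sigma>0$ we have
\[
|\E\,(f-P_\sigma f)(W)|\ll n^4\sqrt\sigma+e^{-cn}.
\]
\end{proposition}

\begin{proposition}\label{Prop:Fine}
Let $k\geq1$ and $A\geq0$ be given, and put $\sigma=n^{-2A-10}$. There is a constant $C$
such that, for all smooth $f$,
\[
|\E\,(\Delta^kP_\sigma f)(W)|\ll n^k(\log n)^C\|f\|_\infty.
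\]
\end{proposition}

To deduce Theorem~B~(ii), write
\[
(1-P_t)^kf=(1-P_\sigma)(1-P_t)^kf+(-\Delta)^kP_\sigma\Big(\int_0^tP_r\,dr\Big)^kf.
\]
By Proposition~\ref{Prop:Crude}, the first term contributes $\mathcal O(n^{-A-1})$. By
Proposition~\ref{Prop:Fine}, the second contributes $\mathcal O((nt)^k(\log n)^C)$.

\subsection{The differential of the word map}
Extend $u\mapsto\Ad u(X)$ linearly to the group ring $\R[F]$. This is a
$*$-representation on $\mathfrak g$, where $u^*=u^{-1}$. Put $u_p=y_1\cdots y_{p-1}$ if
$\varepsilon_p=1$, and $u_p=y_1\cdots y_p$ otherwise. The Fox derivatives of $w$ are
\[
D_i=\sum_{p:\,i_p=i}\varepsilon_pu_p,
\qquad\text{and they satisfy}\qquad w-1=\sum_iD_i(x_i-1).
\]
If each $X_i$ is replaced by $\exp(tH_i)X_i$, the product rule gives
\begin{equation}\label{Eq:Fox}
\frac{dW}{dt}\Big|_{t=0}=\Big(\sum_i\Ad(D_i)H_i\Big)W.
\end{equation}
The same formula holds for any other word. Define
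\[
J=\sum_iD_iD_i^*,\qquad Q=1-\ell^{-2}J.
\]
In every unitary representation of $F$ we have $0\leq J\leq\ell^2$, and hence
$0\leq Q\leq1$.

\begin{lemma}\label{Lem:Gap}
There is a constant $\gamma>0$ such that $\Pb(\|\Ad Q\|>1-2\gamma)\ll e^{-cn}$.
\end{lemma}

\begin{proof}
We first show that $J$ is bounded below in the left regular representation. Let
$\xi\in\ell^2(F)$ be a unit vector, and put
$\eta^2=\langle J\xi,\xi\rangle=\sum_i\|D_i^*\xi\|^2$. From
$w^{-1}-1=\sum_i(x_i^{-1}-1)D_i^*$ we get $\|w\xi-\xi\|\leq2\sqrt d\,\eta$. Hence
$\xi_p=u_p^{-1}\xi$ is moved by at most $2\sqrt d\,\eta$ under $w_p=u_p^{-1}wu_p$. Also,
\begin{equation}\label{Eq:Cross}
\eta^2=\ell+\sum_{p\neq q,\ i_p=i_q}\varepsilon_p\varepsilon_q\langle\xi_p,\xi_q\rangle.
\end{equation}

Let $p\neq q$ and $i_p=i_q$. We claim that $w_p$ and $w_q$ do not commute. The
centralizer of the non-power $w$ is $\langle w\rangle$, and $w$ is conjugate to no other
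element of this group. So if $w_p$ and $w_q$ commuted, we would have $u_p=w^ju_q$ for
some $j$. In the Cayley tree, the edge from $u_p$ to $u_px_{i_p}$ is the $p$-th edge of
the path from $1$ to $w$. Thus $w^j$, which shifts the axis of $w$ by $j\ell$, would
carry the $q$-th edge to the $p$-th. This is impossible, since $0<|p-q|<\ell$.

It follows that $w_p,w_q$ freely generate a subgroup $H$. Write each element of $F$ as
an element of $H$ times a fixed right coset representative. Let $B_p$ be the set of
elements whose $H$-component does not begin with $w_p^{\pm1}$, and define $B_q$ likewise.
The translates $w_p^jB_p$ are disjoint. So, for each integer $r\geq1$, one of those with
$0\leq j<r$ carries at most $1/r$ of the mass $|\xi_p|^2$, and therefore
\[
\|\mathbf 1_{B_p}\xi_p\|\leq r^{-1/2}+2r\sqrt d\,\eta.
\]
As $B_p\cup B_q=F$, we obtain $|\langle\xi_p,\xi_q\rangle|\leq2r^{-1/2}+4r\sqrt d\,\eta$.
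With $r=16\ell^2$, Equation (\ref{Eq:Cross}) gives
$\eta^2+64\ell^4\sqrt d\,\eta\geq\ell/2$. Hence $\eta$ is bounded away from $0$, and $Q$
has norm at most $1-3\gamma$ on $\ell^2(F)$ for some $\gamma>0$.

Bordenave and Collins \cite{BC} prove strong asymptotic freeness for
$X_i\otimes\overline X_i$, restricted to the orthogonal complement of the invariant
vector, for independent Haar elements $X_i$ of $\U(n)$. That is, for each fixed $Y$ in the
group ring, $\|\Ad Y\|$ converges in probability to the norm of $Y$ on $\ell^2(F)$; see
also \cite{MdS}. Since $\Ad$ is trivial on scalars, the same holds for $\SU(n)$. Thus
$\E\|\Ad Q\|\leq1-3\gamma+o(1)$. The function $\|\Ad Q\|$ on $G^d$ has Lipschitz constant
$\mathcal O(1)$, and (\ref{Eq:Conc}) completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Crude}}
Let $\partial_{i,b}$ be the derivative along $X_i\mapsto\exp(te_b)X_i$. These vector
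fields preserve Haar measure. Let $\psi$ be a piecewise linear function of $\|\Ad Q\|$
with values in $[0,1]$, equal to $1$ if $\|\Ad Q\|\leq1-2\gamma$ and to $0$ if
$\|\Ad Q\|\geq1-\gamma$. Consider the vector fields
\[
Y_a=\psi\sum_{i,b}\big\langle\Ad(D_i^*)(\Ad J)^{-1}e_a,e_b\big\rangle\,\partial_{i,b}.
\]
On the support of $\psi$ we have $\Ad J\geq\gamma\ell^2$. The coefficients of $Y_a$
therefore have Lipschitz constant $\mathcal O(1)$, and $|\dv Y_a|\ll n^2$. By
(\ref{Eq:Fox}), $Y_a[\varphi(W)]=\psi\cdot(\partial_a\varphi)(W)$ for smooth $\varphi$.
Integration by parts gives
\[
|\E\,\psi\cdot(\partial_a\varphi)(W)|\ll n^2\|\varphi\|_\infty.
\]
Take $\varphi=\partial_aP_rf$, use (\ref{Eq:Grad}), and sum over $a$. This shows that
$|\E\,\psi\cdot(\Delta P_rf)(W)|\ll n^4r^{-1/2}$. Now integrate over $0<r<\sigma$, and
note that $\E(1-\psi)\ll e^{-cn}$ by Lemma~\ref{Lem:Gap}. \qed

\subsection{Trace polynomials}
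To remove the loss of powers of $n$ in the preceding argument, we replace
$(\Ad J)^{-1}$ by a polynomial. For an integer $M\geq1$ put
\[
R_i=\ell^{-2}D_i^*\sum_{j<M}Q^j,\qquad\text{so that}\qquad\sum_iD_iR_i=1-Q^M.
\]
Define
\[
Z_a=\sum_{i,b}\langle\Ad(R_i)e_a,e_b\rangle\,\partial_{i,b},\qquad
Z_a^*=-Z_a-\dv Z_a,
\]
and
\[
\mathcal T=\frac1n\sum_a(Z_a^*)^2,\qquad\Phi_k=\mathcal T^k1.
\]
These definitions make sense on $\U(n)^d$ as well, with $e_a$ still running over a basis
of $\mathfrak g$. The functions $\Phi_k$ do not change when the $X_i$ are multiplied by
scalars, so their law is the same on $\U(n)^d$ and on $G^d$.

A \emph{trace polynomial} is a polynomial, with coefficients independent of $n$, in $1/n$
and the traces $\tr u$ with $u\in F\setminus\{1\}$. It has \emph{length} at most $L$ if,
in each monomial, the exponent of $1/n$ and the total length of the words are both at
most $L$. The exclusion of $\tr1=n$ is essential: by Lemma~\ref{Lem:Stat}~(ii), a fixed
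trace polynomial has bounded moments as $n\to\infty$.

\begin{lemma}\label{Lem:Trace}
\begin{enumerate}
\item For all $n\geq2$, we have
$|Z_{a_1}^*\cdots Z_{a_r}^*1|\ll_r(nM)^{2r}$. In particular,
$|\Phi_k|\ll_k n^{5k}M^{4k}$.
\item There is a trace polynomial of length $\mathcal O_k(M)$ which equals $\Phi_k$ for
all $n\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\|\Ad Q\|\leq1$ everywhere, and the derivatives of $\Ad Q$ and $\Ad D_i^*$
of any fixed order have bounded norm. By the product rule, a derivative of order $j$ of a
coefficient of $Z_a$ is $\mathcal O_j(M^{j+1})$. The function
$Z_{a_1}^*\cdots Z_{a_r}^*1$ is a sum of $\mathcal O_r(n^{2r})$ products of $r$ such
derivatives, of total order $r$.

(ii) Let $\mathcal A$ be the algebra of trace polynomials, and let $\mathcal M$ consist
of the finite sums $\sum\Phi_uu$ with $\Phi_u\in\mathcal A$ and $u\neq1$. We use the
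identities
\begin{equation}\label{Eq:Magic}
\sum_ae_aYe_a=-\tr Y+\frac Yn,\qquad
\sum_a\tr(e_aY)\tr(e_aY')=-\tr YY'+\frac{\tr Y\tr Y'}n,
\end{equation}
valid for all complex matrices $Y,Y'$.

Consider first the divergence of $Z_a$. Let $g$ be a word in the support of $R_i$, and put
$H=ge_ag^{-1}$. By (\ref{Eq:Fox}), $\partial_{i,b}H$ is a signed sum of commutators
$[ve_bv^{-1},H]$, with $v$ a prefix of $g$. Since $\tr H=0$, the first identity in
(\ref{Eq:Magic}) gives
\[
\sum_b\big\langle[ve_bv^{-1},H],e_b\big\rangle
=\tr(v)\tr(v^{-1}H)-\tr(v^{-1})\tr(vH).
\]
This vanishes for $v=1$, the only case in which a factor $n$ could arise. Hence
$\dv Z_a=\tr(e_a\Xi)$ for some $\Xi\in\mathcal M$ independent of $a$.

Next, for $u\neq1$, Equation (\ref{Eq:Fox}) shows that $Z_au$ is a linear combination of
terms $ve_av^{-1}u$, where the words $v$ and the coefficients do not depend on $a$ or
$n$. Such a term has trace $\tr(e_av^{-1}uv)$. It follows that, for every
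$\Phi\in\mathcal A$, there is $\Xi_\Phi\in\mathcal M$ with
\[
Z_a^*\Phi=\tr(e_a\Xi_\Phi)\qquad\text{for all }a.
\]
To prove $\mathcal T\mathcal A\subseteq\mathcal A$, it remains to show that, for
$\Phi\in\mathcal A$ and $u\neq1$,
\[
\sum_aZ_a^*\big(\Phi\tr(e_au)\big)
=\sum_a\tr(e_a\Xi_\Phi)\tr(e_au)-\Phi\sum_a\tr(e_aZ_au)
\]
lies in $n\mathcal A$. For the first sum on the right, this follows from the second
identity in (\ref{Eq:Magic}). The second sum is a linear combination of expressions
\[
\sum_a\tr(e_ave_av^{-1}u)=-\tr(v)\tr(v^{-1}u)+\frac{\tr u}n.
\]
As $u\neq1$, at most one of the words $v$ and $v^{-1}u$ is trivial, so these expressions
lie in $n\mathcal A$ too.

The words in the support of $R_i$ have length $\mathcal O(M)$. The formulae above thus
show that $\mathcal T$ takes length $L$ to length $\mathcal O(L+M)$, and (ii) follows by
induction.
\end{proof}

For fixed $M$, the second moment of $\Phi_k$ is therefore bounded in $n$. We need to let
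$M$ grow. The following application of the method of \cite{CGTH} allows this.

\begin{lemma}\label{Lem:Interpol}
For every integer $j\geq1$ there is a constant $C$ with the following property. Let
$\Phi$ be a trace polynomial of length at most $L$, where $L\geq1$ is an integer, and
suppose that $|\Phi|\leq\Theta n^j$ on $\U(n)^d$ for all $n\geq2$. Then, for Haar measure
on $\U(n)^d$,
\[
\E|\Phi|^2\leq C\Theta^2L^C\qquad(n\geq CL^C).
\]
\end{lemma}

\begin{proof}
We use the Weingarten formula \cite{CS}. For $n\geq r$, the expectation of a product of
$r$ entries of a Haar unitary matrix and $r$ conjugate entries is a sum of products of
Kronecker symbols with rational functions of $n$. The denominators of these functions
divide $\prod_{|i|<r}(n+i)^r$. Unbalanced products have expectation $0$. It follows that,
for $n\geq L$, the quantity $n^{2L}\prod_{|i|\leq L}(n+i)^L\cdot\E|\Phi|^2$ is a polynomial
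in $n$. Hence
\[
\prod_{i=1}^L\Big(1-\frac{i^2}{n^2}\Big)^L\cdot\E|\Phi|^2=\Pi(1/n),
\]
where $\Pi(y)$ is a real Laurent polynomial with no exponent exceeding $5L^2$. Since
$\E|\Phi|^2$ is bounded as $n\to\infty$, $\Pi$ is a polynomial.

Put $q=5L^2+2j$ and $N=4q^2$. For $n\geq N$, the product on the left lies in $[\frac12,1]$.
The polynomial $\tilde\Pi(y)=y^{2j}\Pi(y)$ has degree at most $q$, and
$|\tilde\Pi(1/n)|\leq\Theta^2$ for all $n\geq N$. Let $\Sigma$ be the maximum of
$|\tilde\Pi|$ on $[0,1/N]$. On this interval, Markov's inequality gives
$|\tilde\Pi'|\leq2q^2N\Sigma$, and every point lies within $N^{-2}$ of some $1/n$ with
$n\geq N$. Thus $\Sigma\leq\Theta^2+\Sigma/2$, that is, $\Sigma\leq2\Theta^2$. Applying
Markov's inequality $2j$ times, we find that
$|\tilde\Pi^{(2j)}|\leq2\Theta^2(2q^2N)^{2j}$ on $[0,1/N]$. As $\tilde\Pi$ vanishes to order
$2j$ at $0$, Taylor's theorem gives the same bound for $|\Pi|$.
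\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Fine}}
Take $M=\lceil\log^2n\rceil$. With this value of $M$ held fixed, Lemma~\ref{Lem:Trace}
holds in every dimension, so Lemma~\ref{Lem:Interpol} applies to $\Phi_k$. It gives
\begin{equation}\label{Eq:PhiBound}
\E|\Phi_k|\ll(\log n)^C.
\end{equation}
By Lemma~\ref{Lem:Gap}, the quantity $\eta=\E\|\Ad Q\|^M$ is
$\mathcal O((1-2\gamma)^M+e^{-cn})$, and so decays faster than every power of $n$.

For smooth $\varphi$ on $G$, Equation (\ref{Eq:Fox}) yields
\[
(\partial_a\varphi)(W)=Z_a[\varphi(W)]
+\sum_b\langle\Ad(Q^M)e_a,e_b\rangle\,(\partial_b\varphi)(W).
\]
Hence, for smooth $\Phi$ on $G^d$,
\[
\Big|\E\,\Phi\cdot(\partial_a\varphi)(W)-\E\,(Z_a^*\Phi)\cdot\varphi(W)\Big|
\leq\eta\,n^2\|\Phi\|_\infty\max_b\|\partial_b\varphi\|_\infty.
\]
Expand $\Delta^k$, and use this inequality $2k$ times in each of the at most $n^{2k}$
terms, starting from $\Phi=1$. The functions $\Phi$ that occur are bounded by a fixed
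power of $n$, by Lemma~\ref{Lem:Trace}~(i). The derivatives of $P_\sigma f$ that occur are
bounded by a fixed power of $n$ times $\|f\|_\infty$, by (\ref{Eq:Grad}). We conclude that
\[
\E\,(\Delta^kP_\sigma f)(W)=n^k\,\E\,\Phi_k\cdot(P_\sigma f)(W)
+\mathcal O\big(\eta\,n^{\mathcal O(1)}\|f\|_\infty\big).
\]
The proposition now follows from (\ref{Eq:PhiBound}). \qed

\section{Equidistribution of words}\label{Sec:Equi}

\subsection{Proof of Theorem A}
The measure in (\ref{Eq:Main}) is invariant under conjugation, so its norm may be computed
by testing against smooth class functions. Let $f$ be such a function with $|f|\leq1$. We
have to show that
\begin{equation}\label{Eq:Goal}
\E f(W)=\sum_{|\chi|\leq A}\langle f,\chi\rangle b_\chi+\mathcal O(n^{-A-1}),
\end{equation}
uniformly in $f$. Put
\[
B=\frac1\kappa,\quad\delta=\frac\kappa{4B+10},\quad\tau=n^{-\delta},\quad t=\frac\tau n,
\quad K=n^{\kappa/2}=n^{(2B+5)\delta},
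\]
and fix an integer $k$ with $k\delta\geq A+2$. The argument has three steps: we damp the
characters of large size, evaluate the contribution of those of size at most $K$, and bound
the rest pointwise.

First, let $h=f-(1-P_t)^kf$. Then $|h|\leq2^k$, and Theorem~B~(ii) gives
\[
\E f(W)=\E h(W)+\mathcal O(n^{-A-1}).
\]
We have $h=\sum_\chi\theta_\chi\langle f,\chi\rangle\chi$, where
$\theta_\chi=1-(1-e^{-tc_\chi})^k$. With $z=e^{-\tau/2}$, Lemma~\ref{Lem:Elem}~(ii) shows
that
\[
0\leq\theta_\chi\leq\min(1,kz^{|\chi|}),\qquad\text{and}\qquad
\theta_\chi=1+\mathcal O(\tau^k)\quad\text{for }|\chi|\leq A.
\]
Write $h=h_1+h_2$, where $h_1$ collects the terms with $|\chi|\leq K$.

Second, by Corollary~\ref{Cor:Coeff} and Lemma~\ref{Lem:Elem}~(i),
\[
\sum_{A<|\chi|\leq K}|b_\chi|\ll\sum_{A<s\leq2A+2}n^{-s}+\sum_{s>2A+2}(4n^{-1/2})^s
\ll n^{-A-1}.
\]
As $|\langle f,\chi\rangle|\leq1$, it follows that $\E h_1(W)$ equals the right-hand side of
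(\ref{Eq:Goal}).

Third, let $\Omega$ be the event that $|\tr W^j|\leq n^\delta j^B$ for all $j\geq1$. For
$j\geq n^\kappa$ this inequality is trivial. Hence, by Lemma~\ref{Lem:Stat}~(i),
\[
\Pb(\Omega^c)\ll n^\kappa\exp(-cn^{2\delta}).
\]
On $\Omega$, Lemma~\ref{Lem:Cauchy} gives
\[
\log\sum_\chi z^{|\chi|}|\chi(W)|^2\ll\frac{n^{2\delta}}\tau\sum_{j\geq1}j^{2B-1}z^j
\ll n^{(2B+3)\delta}.
\]
Using the Cauchy--Schwarz inequality and $\sum_\chi|\langle f,\chi\rangle|^2\leq1$, we
obtain on $\Omega$
\[
|h_2(W)|^2\leq k^2z^K\sum_\chi z^{|\chi|}|\chi(W)|^2
\leq k^2\exp\Big(-\tfrac12n^{(2B+4)\delta}+\mathcal O\big(n^{(2B+3)\delta}\big)\Big).
\]
Outside $\Omega$ we use $|h_2|\leq2^k+|h_1|$. Since $\int|h_1|^2\,dm\leq1$,
Lemma~\ref{Lem:Stat}~(iii) yields
\[
\E\,\mathbf 1_{\Omega^c}|h_2(W)|\leq(2^k+2)\,\Pb(\Omega^c)^{1/2}.
\]
Thus $\E|h_2(W)|$ decays faster than every power of $n$, and (\ref{Eq:Goal}) is proved.
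\qed

\subsection{Commutators and proper powers}
The characters of size $1$ are $\tr$ and $\overline{\tr}$. The number $b=\E\tr W$ is real,
because complex conjugation preserves $m$. Theorem~A with $A=1$ therefore reads
\begin{equation}\label{Eq:First}
\big\|\mu_w-\big(1+b\,(\tr+\overline{\tr})\big)\cdot m\big\|=\mathcal O(n^{-2}).
\end{equation}
By Diaconis and Shahshahani \cite{DS}, for fixed $q\geq1$ the trace of the $q$-th power of a
Haar unitary matrix converges, with all moments, to a complex Gaussian variable of variance
$q$. The same holds in $\SU(n)$, since moments of degree less than $n$ agree in the two
groups. For the commutator we have $b=1/n$, and so
\[
\|\mu_{[x_1,x_2]}-m\|\sim\frac2{\sqrt\pi\,n}.
\]
Hence the rate in Theorem~A cannot be improved in general.

Any non-trivial word has the form $w^q$ with $w$ a non-power. By Theorem~A, its law is
within $\mathcal O(1/n)$ of the law of the $q$-th power of a Haar element. For $q\geq2$ its
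trace then has a Gaussian limit of variance $q$ rather than $1$. We have proved the
following.

\begin{corollary}
A word $u\in F$ satisfies $\|\mu_u-m\|\to0$ as $n\to\infty$ if and only if $u$ is a
non-power.
\end{corollary}

\subsection{Proof of Theorem C}
Haar elements of $\U(n)$ can be written as $\omega_iX_i$, where the $\omega_i$ are uniform on
the unit circle, the $X_i$ are Haar elements of $G$, and all are independent. The value of
$w$ is then $w(\omega_1,\ldots,\omega_d)\,w(X)$. The scalar
$\omega\,w(\omega_1,\ldots,\omega_d)$ is uniform and independent of $X$. If $w\notin[F,F]$,
this is already true of $w(\omega_1,\ldots,\omega_d)$.

In both cases, the law in question is the image of $d\omega\otimes\mu_w$ under the map
$(\omega,g)\mapsto\omega g$. The image of $d\omega\otimes m$ is Haar measure on $\U(n)$. The
image of $d\omega\otimes(\tr\cdot\,m)$ is zero: with $\zeta=e^{2\pi i/n}$, the substitution
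$(\omega,g)\mapsto(\zeta^{-1}\omega,\zeta g)$ leaves the map unchanged and multiplies the
measure by a non-trivial root of unity. The same applies to $\overline{\tr}$. The first
assertion of the theorem thus follows from (\ref{Eq:First}).

For a Haar element of $\U(n)$, statement (i) is Dyson's classical theorem, statement (ii) is
proved by Ben Arous and Bourgade \cite{BB}, and statement (iii) is due to Chhaibi, Madaule and
Najnudel \cite{CMN}. All three carry over to $\omega W$ by convergence in total variation.
Finally, the quantities in (ii) and (iii) are the same for $W$ and for $\omega W$. \qed

\end{document}
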